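\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dv}{div}
\def\Xint#1{\mathchoice
{\XXint\displaystyle\textstyle{#1}}%
{\XXint\textstyle\scriptstyle{#1}}%
{\XXint\scriptstyle\scriptscriptstyle{#1}}%
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}%
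\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}
\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\dashint{\Xint-}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Harmonic mappings into an annulus]{Harmonic mappings into an annulus:\\
the Nitsche bound without round boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 31A05; Secondary 30C62, 30C20}
\keywords{Nitsche bound, harmonic mappings, second complex dilatation}

\begin{abstract}
Harmonic homeomorphisms of $A(r,R)$ onto $A(r_*,R_*)$ are known to obey the
Nitsche bound $\frac{R_*}{r_*}\ge\frac12\left(\frac Rr+\frac rR\right)$. We prove
the same bound for every injective harmonic mapping \emph{into} $A(r_*,R_*)$ that
winds around the hole, whatever the shape of its image. This was conjectured by
Iwaniec, Kovalev and Onninen. More generally, if $h$ is harmonic in $A(1,R)$, has
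nonnegative Jacobian and winding number $n\ge1$, and $\abs h>1$, then its quadratic
mean on the circle of radius $\rho$ is at least $\frac12(\rho^n+\rho^{-n})$. We
find all cases of equality. The method also shows that if a doubly connected domain
of finite modulus admits a harmonic homeomorphism onto a given target, then so does
every one of smaller modulus. This solves the domain comparison problem of the same
authors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Overview}

Two classical facts govern conformal mappings of the annulus
\[
A(r,R)=\{z\in\C\colon r<\abs z<R\},\qquad \Mod A(r,R)=\log\frac Rr .
\]
By Schottky's theorem, it can be mapped \emph{onto} $A(r_*,R_*)$ only when the two
moduli agree. By the monotonicity of the modulus, it can be embedded \emph{into}
$A(r_*,R_*)$, so as to separate the boundary circles, only when $R_*/r_*\ge R/r$.
This paper gives the harmonic counterpart of the second fact.

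The counterpart of the first was proposed by Nitsche~\cite{Ni} in 1962: a harmonic
homeomorphism of $A(r,R)$ onto $A(r_*,R_*)$ exists if and only if
\begin{equation}\label{nb}
\frac{R_*}{r_*}\ge\frac12\left(\frac Rr+\frac rR\right).
\end{equation}
Weaker estimates were found by Lyzzaik~\cite{Ly}, Weitsman~\cite{We} and
Kalaj~\cite{Ka}. Iwaniec, Kovalev and Onninen proved~\eqref{nb} for
$\log(R/r)\le3/2$ in~\cite{IKO1}, and for all annuli in~\cite{IKO2}. Their
theorems allow any outer boundary for the image, but its inner boundary must be a
circle. They asked whether this requirement can be dropped.

\begin{conjecture}[{\cite[Conjecture~1.11]{IKO3}}]\label{conj}
Let $\Omega$ be a doubly connected domain, and let
$h\colon\Omega\to\C\setminus\{0\}$ be harmonic and not homotopic to a constant in
$\C\setminus\{0\}$. Then
\begin{equation}\label{half}
\frac{\sup_\Omega\abs h}{\inf_\Omega\abs h}\ge\cosh\left(\tfrac12\Mod\Omega\right).
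\end{equation}
If $h$ is injective, then
\begin{equation}\label{full}
\frac{\sup_\Omega\abs h}{\inf_\Omega\abs h}\ge\cosh\left(\Mod\Omega\right).
\end{equation}
\end{conjecture}

Inequality~\eqref{half} was recently established by Deng, Li, Liu and
Ma~\cite{DLLM}, together with the Nitsche bound in higher dimensions. They also
extended~\eqref{nb} to bounded harmonic mappings of nonzero degree with
$\abs h\ge r_*$ whose modulus tends, in $L^2$, to $r_*$ and $R_*$ at the two
boundary circles. There the boundary is again round, and the bound is the same for
all degrees. To our knowledge, \eqref{full} has remained open.

\subsection{The Nitsche bound}
We prove~\eqref{full}, and find that injectivity matters only through the sign of
the Jacobian $J(z,h)=\abs{h_z}^2-\abs{h_{\bar z}}^2$. By the \emph{winding number}
of $h$ we mean the winding number about $0$ of the image of a Jordan curve that
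separates the complementary components of $\Omega$.

\begin{theorem}\label{thmain}
Let $\Omega$ be a doubly connected domain and $h\colon\Omega\to\C\setminus\{0\}$
a harmonic mapping with winding number $n\ne0$. If the Jacobian of $h$ does not
change sign, then
\[
\frac{\sup_\Omega\abs h}{\inf_\Omega\abs h}\ge\cosh\left(n\Mod\Omega\right).
\]
In particular, the injective case~\eqref{full} of Conjecture~\ref{conj} is true.
\end{theorem}

The sign condition cannot be omitted, as the mapping $z+1/\bar z$ of $A(1/R,R)$
shows. For $\abs n\ge2$ the bound appears to be new even for mappings onto a round
annulus. It occurs in~\cite{Ka2} as the condition for the existence of a radial
harmonic mapping of degree $n$.

The supremum can be replaced by a circular mean. Let $\A=A(1,R)$ and
$C_\rho=\{z\colon\abs z=\rho\}$. For $n\ge1$, denote by $\Ha_n(\A)$ the class of
harmonic mappings $h\colon\A\to\C$ with
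\[
\abs h>1,\qquad J(z,h)\ge0,\qquad\text{winding number } n .
\]
Neither injectivity nor any boundary behavior is assumed.

\begin{theorem}\label{thmean}
If $h\in\Ha_n(\A)$, then
\[
\left(\dashint_{C_\rho}\abs h^2\right)^{1/2}\ge
\frac12\left(\rho^n+\frac1{\rho^n}\right),\qquad 1<\rho<R .
\]
\end{theorem}

For $n=1$ and homeomorphisms with $\abs h\to1$ at $C_1$, this is the generalized
Nitsche bound of \cite[Theorem~1.4]{IKO1} and \cite[Theorem~1.6]{IKO2}. The proofs
given there rely on the fact that the means do not decrease as one leaves $C_1$.
This fails in $\Ha_1(\A)$, for instance for $h(z)=z\,e^{2+2/z}$.

\subsection{Extremal mappings}
As in~\cite{IKO1}, put
\[
h^\lambda(z)=\frac1{1+\lambda}\left(z+\frac\lambda{\bar z}\right),
\qquad 0\le\lambda\le1 .
\]
Equality holds in Theorem~\ref{thmean} for $h^1(z^n)$. The other members of this
family are extremal when the \emph{dilatation} $\nu=h_{\bar z}/\overline{h_z}$ is
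bounded away from the unit circle near $C_1$.

\begin{theorem}\label{thqc}
Let $h\in\Ha_n(\A)$ and $0\le\lambda\le1$, and suppose that
$\limsup_{\abs z\searrow1}\abs{\nu(z)}\le\lambda$. Then
\begin{equation}\label{qc}
\left(\dashint_{C_\rho}\abs h^2\right)^{1/2}\ge
\frac{\rho^n+\lambda\rho^{-n}}{1+\lambda},\qquad 1<\rho<R .
\end{equation}
\end{theorem}

The hypothesis always holds with $\lambda=1$, which gives Theorem~\ref{thmean}. For
$n=1$ and mappings that take $C_1$ homeomorphically onto itself, \eqref{qc} is
\cite[Theorem~1.9]{IKO3}.

\begin{theorem}[Uniqueness]\label{thuni}
In the setting of Theorem~\ref{thqc}, suppose that equality holds in~\eqref{qc}
for one $\rho$, or that $\sup_\A\abs h=(R^n+\lambda R^{-n})/(1+\lambda)$. Then
$h(z)=\alpha h^\lambda(z^n)$ for some $\abs\alpha=1$.
\end{theorem}

\subsection{Arbitrary targets}
For a round target, \eqref{nb} says that the moduli of the admissible domains fill
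an interval starting at $0$. This turns out to be true for every target.

\begin{theorem}\label{thcomp}
Let $\Omega$ and $\Omega^*$ be doubly connected domains, with $\C\setminus\Omega^*$
unbounded. Suppose there is a harmonic homeomorphism of $\Omega$ onto a subdomain of
$\Omega^*$ that separates the complementary components of $\Omega^*$. Then every
doubly connected domain $\Omega_\circ$ with $\Mod\Omega_\circ<\Mod\Omega$ admits a
harmonic homeomorphism onto $\Omega^*$.
\end{theorem}

This proves the Domain Comparison Principle posed in \cite[Problem~1.5]{IKO4}; see
Remark~\ref{remcomp}. Earlier existence theorems for general targets require
$\Mod\Omega_\circ$ to be less than the affine modulus of $\Omega^*$~\cite{IKO4},
or close to $\Mod\Omega^*$~\cite{KL}.

The main step is in Section~\ref{secdil}. There we replace $h$ by a mapping with the
same dilatation which takes the inner circle to the unit circle and is dominated by
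$h$ on the outer circle. The domination comes from the argument principle, applied
to the difference of the two mappings. Section~\ref{secround} estimates the new
mapping. It does not rely on the known cases of the Nitsche bound.

\section{Background}\label{secback}

Fix $n\ge1$. We work in the variable $\zeta=t+i\theta=n\log z$, so that $\theta$ is
taken modulo $2\pi n$. The annulus $A(1,R)$ becomes the cylinder
$S_T=\{0<t<T\}$ with $T=n\log R$. Let $\Gamma_t$ be the circle at height $t$, and
put $\norm f_t=(\dashint_{\Gamma_t}\abs f^2)^{1/2}$. A continuous zero-free
function has winding number $n$ exactly when it equals $e^w$ with $w-\zeta$
single-valued. In these coordinates $h^\lambda(z^n)=G(t)e^{i\theta}$, where
\[
G(t)=G_\kappa(t)=\cosh t+\kappa\sinh t,\qquad
\kappa=\frac{1-\lambda}{1+\lambda}\in[0,1].
\]
We shall use the relations
\begin{equation}\label{G}
G''=G,\qquad G\ge1,\qquad \tanh t\le G'/G\le1\qquad(t\ge0).
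\end{equation}

Let $h$ be harmonic, with nonnegative Jacobian and nonzero winding number. Then
$\bar\nu=\overline{h_{\bar\zeta}}/h_\zeta$ is holomorphic and $\abs\nu\le1$. If
$\nu$ were a unimodular constant, the image of $h$ would lie in a line and the
winding number would vanish. Hence $\abs\nu<1$, and $h$ solves
\begin{equation}\label{belt}
F_{\bar\zeta}=\nu\,\overline{F_\zeta}.
\end{equation}
The solutions of~\eqref{belt} form a real vector space. Solutions of class
$W^{1,2}_{\rm loc}$ are smooth by elliptic regularity. They are harmonic because
$\nu_\zeta=0$ gives $F_{\zeta\bar\zeta}=\nu\overline{F_{\zeta\bar\zeta}}$.

We need the argument principle of~\cite{DHL}: the zeros of a nonconstant solution
are isolated, and each has positive index. In particular, nonconstant solutions are
open mappings. Moreover, a solution has no zeros between two disjoint homotopic
Jordan curves on which it is zero-free and has the same winding number.

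\begin{lemma}\label{rouche}
Let $F_1$ and $F_2$ solve~\eqref{belt} in a cylinder and be continuous in its
closure. Suppose that on each boundary circle one of them has winding number $n$ and
is strictly larger in modulus than the other. Then $F_1-F_2$ has no zeros.
\end{lemma}

\begin{proof}
The solution $F_1-F_2$ has winding number $n$ on both boundary circles.
\end{proof}

We also use standard properties of quasiregular mappings, that is, of
$W^{1,2}_{\rm loc}$ solutions of $\abs{w_{\bar\zeta}}\le k\abs{w_\zeta}$ with
$k<1$; see~\cite{AIM}. For fixed $k$ this class is closed under locally uniform
convergence. Its nonconstant members are open and obey the argument principle. The
injective ones, and their inverses, preserve sets of measure zero.

\section{Mappings with a prescribed dilatation}\label{secdil}

Harmonic mappings of a disk with a given dilatation were constructed by Hengartner
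and Schober~\cite{HS}. Freezing the coefficient and applying Schauder's theorem is
the usual way to solve such nonlinear mapping problems~\cite{AIM}. Counting
coincidences of two mappings by boundary winding numbers is also a familiar device;
compare~\cite{HeS}. Here we combine the two. We let the normalization point move,
so that the fixed point is forced to meet the given mapping.

Fix $0\le k<1$. Let $\M$ be the set of measurable functions $\mu$ on $S_T$ with
$\abs\mu\le k$, regarded as a closed convex subset of $L^2(S_T)$.

\begin{lemma}\label{linear}
Let $b>0$ be a smooth function on $\Gamma_T$. For each $\mu\in\M$ there is a unique
pair $(s,w)$, with $s\in\R$, $w=u+iv$ and
$w-\zeta\in W^{1,2}(S_T)\cap C(\overline{S_T})$, such that
\begin{equation}\label{lin}
w_{\bar\zeta}=\mu\,\overline{w_\zeta},\qquad u=0\ \text{on }\Gamma_0,\qquad
u=sb\ \text{on }\Gamma_T,\qquad v(0)=0 .
\end{equation}
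It satisfies $s>0$ and $u\ge0$. The map $\mu\mapsto(s,w-\zeta)$ from $\M$ to
$\R\times C(\overline{S_T})$ is continuous and has compact range.
\end{lemma}

\begin{proof}
Write gradients as complex numbers, $\nabla u=u_t+iu_\theta$. The equation
in~\eqref{lin} is equivalent to
\begin{equation}\label{sigma}
\nabla v=i\sigma\nabla u,\qquad \sigma=\frac{1-\mu}{1+\mu}.
\end{equation}
Here $\re\sigma\ge1/K$ and $\abs\sigma\le K$, with $K=(1+k)/(1-k)$. Given $u$, such
a function $v$ exists locally if and only if $\dv(\sigma\nabla u)=0$.

Let $u^\circ$ be the unique weak solution of this uniformly elliptic equation with
boundary values $0$ on $\Gamma_0$ and $b$ on $\Gamma_T$. By the maximum principle,
$u^\circ\ge0$. By Meyers' theorem~\cite{Me}, which allows nonsymmetric coefficients,
$\norm{\nabla u^\circ}_{L^p}\le C$ with $p>2$ and $C$ independent of $\mu$. The
period of the conjugate function around the cylinder is
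\[
\Pi=\iint_{S_T}\langle\sigma\nabla u^\circ,\nabla\chi\rangle ,
\]
where $\chi\in W^{1,2}(S_T)$ is any function equal to $0$ on $\Gamma_0$ and to $1$
on $\Gamma_T$. The choice $\chi=t/T$ bounds $\Pi$ from above. The choice
$\chi=\min(1,u^\circ/m)$, where $m=\min b$, gives
\[
\Pi=m\iint_{S_T}(\re\sigma)\abs{\nabla\chi}^2\ge\frac{2\pi nm}{KT}.
\]
We must take $u=su^\circ$, and $v-\theta$ is single-valued exactly when
$s=2\pi n/\Pi$. This proves existence and uniqueness. It also shows that $s$ and
$1/s$ are bounded, and that $w-\zeta$ is bounded in $W^{1,p}$, uniformly in $\mu$.

Thus every sequence $(s_j,w_j)$ of solutions has a subsequence converging to some
$(s,w)$, uniformly and weakly in $W^{1,p}$. The limit satisfies the boundary
conditions and $\abs{w_{\bar\zeta}}\le k\abs{w_\zeta}$, so it solves~\eqref{lin} for
some element of $\M$. Hence the range is compact. If $\mu_j\to\mu$ in $L^2$, we can
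pass to the limit in the equation, and uniqueness gives continuity.
\end{proof}

\begin{definition}
A harmonic mapping $f\in C^\infty(\overline{S_T})$ is \emph{$\kappa$-admissible} if
on $\Gamma_0$ we have $f=e^{i\phi(\theta)}$, where $\phi-\theta$ is real and
single-valued, and
\[
\phi'\ge0,\qquad \abs f_t\ge\kappa\phi' .
\]
\end{definition}

\begin{proposition}\label{round}
Let $h$ be harmonic in a neighborhood of $\overline{S_T}$, with $\abs h>1$,
nonnegative Jacobian and winding number $n$. Suppose that its dilatation satisfies
$\abs\nu\le\lambda\le1$ on $\Gamma_0$, and let $\kappa=(1-\lambda)/(1+\lambda)$. Then
\eqref{belt} has a $\kappa$-admissible solution $f$ with $\abs f\le\abs h$ on
$\Gamma_T$.
\end{proposition}

\begin{proof}
Write $h=e^{u_0+iv_0}$, so that $u_0>0$. We use Lemma~\ref{linear} with
$k=\max_{\overline{S_T}}\abs\nu$ and $b=u_0|_{\Gamma_T}$. Given
$(\mu,x)\in\M\times[0,T]$, let $(s,w)$ be the solution, modified by an imaginary
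constant so that $v=v_0$ at the point $\zeta=x$. Let $[y]_0^T$ denote the point of
$[0,T]$ nearest to $y$. The map
\[
(\mu,x)\longmapsto\left(\nu e^{-2iv},\ [\,x-u(x)+u_0(x)\,]_0^T\right)
\]
takes $\M\times[0,T]$ continuously into a compact subset of itself. By Schauder's
theorem it has a fixed point $(\mu,x)$. For the corresponding $w$, put $f=e^w$.
Since $\mu=\nu\bar f/f$, the mapping $f$ solves~\eqref{belt}. It has winding number
$n$, and
\[
\abs f=1\ \text{ on }\Gamma_0,\qquad \abs f=\abs h^s\ \text{ on }\Gamma_T .
\]

We claim that $s\le1$. Suppose $s>1$. Then $u-u_0$ is negative at $\zeta=0$ and
positive at $\zeta=T$, so the fixed point $x$ can be neither $0$ nor $T$. Hence
$u(x)=u_0(x)$, and therefore $f(x)=h(x)$. But $\abs f<\abs h$ on $\Gamma_0$ and
$\abs f>\abs h$ on $\Gamma_T$, so this contradicts Lemma~\ref{rouche}. Thus $s\le1$
and $\abs f\le\abs h$ on $\Gamma_T$.

It remains to check admissibility. Since $v$ is H\"older continuous in
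$\overline{S_T}$, so is $\sigma$. The Schauder estimates for the Dirichlet problem
\cite[Chapters~6 and~8]{GT} show that $\nabla u$ is H\"older continuous in
$\overline{S_T}$, and by~\eqref{sigma} so is $\nabla v$. Repeating this argument
gives $w-\zeta\in C^\infty(\overline{S_T})$. On $\Gamma_0$ we have $u_\theta=0$ and
$\abs f_t=u_t\ge0$. There \eqref{sigma} gives $\phi'=v_\theta=(\re\sigma)\abs f_t$.
Finally, $\re\sigma>0$ and $\kappa\re\sigma\le1$ on $\Gamma_0$, because
$\abs\mu=\abs\nu\le\lambda$.
\end{proof}

\section{Circular means when the hole is round}\label{secround}

\begin{proposition}\label{means}
\textup{(a)} If $f$ is $\kappa$-admissible on $S_T$, then
$\norm f_T\ge G_\kappa(T)$.

\textup{(b)} Let $f_j$ be $\kappa_j$-admissible on $S_{T_j}$. Suppose that
$\kappa_j\to\kappa$, $T_j\to T\in(0,\infty)$ and
$\norm{f_j}_{T_j}\to G_\kappa(T)$. Then, for a subsequence and some $\abs\alpha=1$,
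we have $f_j\to\alpha G_\kappa(t)e^{i\theta}$ locally uniformly in $S_T$, and
\begin{equation}\label{top}
\norm{f_j-\alpha G_\kappa(T)e^{i\theta}}_{T_j}\to0 .
\end{equation}
\end{proposition}

We treat short and long cylinders separately, dividing them at $T_0=0.78$. From
$e^{2T_0}>4.7$ we obtain
\begin{equation}\label{T0}
1-e^{-2T_0}>T_0,\qquad c_0:=\tanh T_0-\frac1{2T_0}>0 .
\end{equation}
In part (b) we may assume that all $T_j$ lie on the same side of $T_0$.

\subsection{The case $T\le T_0$}
Here we adapt the computation in \cite[\S8.1]{IKO1}, which begins by factoring out
the extremal mapping. Write $f=G(t)e^{i\theta}g$. The Laplace equation becomes
\[
(G^2g_t)_t+G^2(g_{\theta\theta}+2ig_\theta)=0 .
\]
Consequently, the means
\[
V(t)=\dashint_{\Gamma_t}\abs g^2,\qquad
D(t)=\dashint_{\Gamma_t}\left(\abs{g_t}^2+\abs{g_\theta}^2\right),\qquad
B(t)=\dashint_{\Gamma_t}\im(\bar gg_\theta)
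\]
satisfy
\begin{equation}\label{ode}
(G^2V')'=2G^2(D+2B).
\end{equation}
Since $\phi'$ has mean $1$, admissibility gives
\[
V(0)=1,\qquad V'(0)=2\dashint_{\Gamma_0}\abs f_t-2\kappa\ge0,\qquad B(0)=0 .
\]
Integration by parts in $\theta$ shows that
$B'=2\dashint_{\Gamma_t}\im(\bar g_tg_\theta)\ge-D$. Hence $B(t)\ge-\int_0^tD$.

Multiply~\eqref{ode} by $\int_t^TG^{-2}=\sinh(T-t)/(G(t)G(T))$ and integrate over
$(0,T)$. Using $V'(0)\ge0$ and then Fubini's theorem, we get
\begin{align*}
\frac{G(T)}2\,(V(T)-1)&\ge\int_0^TG(t)\sinh(T-t)\,(D+2B)\,dt\\
&\ge\int_0^T\left[G(t)\sinh(T-t)-2\int_t^TG(r)\sinh(T-r)\,dr\right]D(t)\,dt .
\end{align*}
Put $y=T-t$. By~\eqref{G} we have $G(r)\le G(t)e^{r-t}$, so the subtracted term is
at most $G(t)(ye^y-\sinh y)$. Thus the bracket is at least $G(t)q(y)$, where
\[
q(y)=e^y\left(1-e^{-2y}-y\right).
\]
By concavity of $1-e^{-2y}-y$ and~\eqref{T0}, $q>0$ on $(0,T_0]$. Therefore
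\begin{equation}\label{short}
\frac{\norm f_T^2}{G(T)^2}-1\ge\frac2{G(T)}\int_0^Tq(T-t)D(t)\,dt\ge0 ,
\end{equation}
which proves (a).

In the setting of (b), inequality~\eqref{short} shows that $\nabla g_j\to0$ in
$L^2(S_{T'})$ for every $T'<T$. Since $\abs{g_j}=1$ on $\Gamma_0$, a subsequence
converges in each $W^{1,2}(S_{T'})$ to a unimodular constant $\alpha$. The harmonic
functions $f_j$ then converge locally uniformly to $\alpha G(t)e^{i\theta}$. The
Fourier coefficient $\dashint_{\Gamma_t}f_je^{-i\theta}$ is a linear combination of
$e^t$ and $e^{-t}$, so its value at $t=T_j$ tends to $\alpha G(T)$. Together with
$\norm{f_j}_{T_j}\to G(T)$, this gives~\eqref{top}. \qed

\subsection{The case $T\ge T_0$}
We pair $f$ with a harmonic mapping that vanishes on $\Gamma_T$ and is parallel to
$f$ on $\Gamma_0$. A pairing with aligned vectors also underlies~\cite{DLLM}; the
test mapping used here is different, being built from a holomorphic function. Expand
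\[
\phi'(\theta)=\sum_{\omega\in\frac1n\Z}a_\omega e^{i\omega\theta},\qquad a_0=1,
\]
and let $c$ be the mean of $\phi-\theta$. Define
\[
\Phi=\theta+c+\sum_{\omega\ne0}\frac{a_\omega}{i\omega}\,
\frac{\cosh\omega(T-t)}{\cosh\omega T}\,e^{i\omega\theta},\qquad
\tau(t,\theta)=\int_t^T\Phi_\theta(r,\theta)\,dr .
\]
The function $\Phi$ is harmonic for $0<t<2T$ and equals $\phi$ for $t=0$ and $t=2T$.
By the maximum principle $\Phi_\theta\ge0$, and so $\tau\ge0$ in $S_T$. Since
$\Phi_t=0$ on $\Gamma_T$, we have $\tau_\theta=\Phi_t$ as well as
$\tau_t=-\Phi_\theta$. Thus $-\tau+i\Phi$ is holomorphic, and
\[
\Psi=\sinh\tau\;e^{i\Phi}=\tfrac12\left(e^{\tau+i\Phi}-e^{-\tau+i\Phi}\right)
\]
is a single-valued harmonic mapping of $S_T$. It vanishes on $\Gamma_T$, and
\[
\Psi_t=\left(-\Phi_\theta\cosh\tau+i\Phi_t\sinh\tau\right)e^{i\Phi}.
\]

By Green's formula, $\dashint_{\Gamma_t}\re(\bar\Psi f_t-\bar f\Psi_t)$ does not
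depend on $t$. Comparing $t=T$ with $t=0$ gives
\begin{equation}\label{green}
\begin{split}
\dashint_{\Gamma_T}\Phi_\theta\re\left(\bar fe^{i\Phi}\right)
&=\dashint_{\Gamma_0}\left(\phi'\cosh\tau+\abs f_t\sinh\tau\right)\\
&\ge\dashint_{\Gamma_0}G(\tau)\,\phi'\ \ge\ G(Y),
\qquad\text{where } Y=\dashint_{\Gamma_0}\tau\phi' .
\end{split}
\end{equation}
The last step is Jensen's inequality for the weight $\phi'$. By Parseval's identity
and the inequality $\tanh y/y\ge1/\cosh^2y$,
\begin{equation}\label{parseval}
Y=T+\sum_{\omega\ne0}\abs{a_\omega}^2\,\frac{\tanh\omega T}{\omega}
\ge T\sum_\omega\frac{\abs{a_\omega}^2}{\cosh^2\omega T}
=T\norm{\Phi_\theta}_T^2\ge T .
\end{equation}
The Cauchy--Schwarz inequality in~\eqref{green} now yields
$\norm f_T\ge\sqrt T\,G(Y)/\sqrt Y$. By~\eqref{G} and~\eqref{T0}, the logarithmic
derivative of $G(y)/\sqrt y$ is at least $c_0$ for $y\ge T_0$. Hence
\begin{equation}\label{long}
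\norm f_T\ge G(T)\,e^{c_0(Y-T)}\ge G(T),
\end{equation}
which proves (a).

In the setting of (b), inequality~\eqref{long} gives $Y_j-T_j\to0$. Pass to a
subsequence for which $e^{ic_j}\to\alpha$. By~\eqref{parseval}, the sums
$\sum_{\omega\ne0}\abs{a_\omega}^2/\omega^2$ associated with $f_j$ tend to $0$, and
so does $\norm{(\Phi_j)_\theta-1}_{T_j}$. It follows that
\[
\norm{f_j-\alpha e^{i\theta}}_0\to0,\qquad
\norm{(\Phi_j)_\theta\,e^{i\Phi_j}-\alpha e^{i\theta}}_{T_j}\to0 .
\]
Then \eqref{green} shows that
$\liminf\dashint_{\Gamma_{T_j}}\re(\bar f_j\alpha e^{i\theta})\ge G(T)$. Together
with $\norm{f_j}_{T_j}\to G(T)$, this gives~\eqref{top}. The boundary values of
$f_j$ thus converge in $L^2$ on both circles, which implies locally uniform
convergence inside. \qed

\begin{remark}
Inequalities~\eqref{green} and~\eqref{parseval} hold for every $T$. Since
$\Phi_\theta$ is nonnegative and has mean $1$, they give
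$\max_{\Gamma_T}\abs f\ge G(T)$ at once. The division into two cases is therefore
not needed for Theorem~\ref{thmain}.
\end{remark}

\section{Proof of Theorems~\ref{thmain}, \ref{thmean} and~\ref{thqc}}

\begin{proof}[Proof of Theorems~\ref{thmean} and~\ref{thqc}]
Let $0<\delta<T<n\log R$. Put
\[
\lambda_\delta=\max\Big(\lambda,\ \max_{\Gamma_\delta}\abs\nu\Big),\qquad
\kappa_\delta=\frac{1-\lambda_\delta}{1+\lambda_\delta}.
\]
Apply Proposition~\ref{round} to $h(\zeta+\delta)$ on $S_{T-\delta}$, and
Proposition~\ref{means}(a) to the resulting mapping $f$. We obtain
\begin{equation}\label{chain}
\norm h_T\ge\norm f_{T-\delta}\ge G_{\kappa_\delta}(T-\delta).
\end{equation}
As $\delta\to0$ we have $\kappa_\delta\to\kappa$. Hence
$\norm h_T\ge G_\kappa(T)$, which is~\eqref{qc} with $T=n\log\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
After a conformal change of variable, and an exhaustion if $\Mod\Omega=\infty$, we
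may assume that $\Omega=A(1,R)$. There is nothing to prove if $\inf\abs h=0$, so
let $\inf\abs h=1$. Replacing $h(z)$ by $h(\bar z)$ if necessary, we make the
Jacobian nonnegative. Replacing $h(z)$ by $h(R/z)$ if necessary, we then make $n$
positive. Since $h$ is open, $\abs h>1$. Thus $h\in\Ha_n(\A)$, and we let
$\rho\nearrow R$ in Theorem~\ref{thmean}.

An injective harmonic mapping has nonvanishing Jacobian by Lewy's theorem
\cite[p.~20]{Du}. If it is not homotopic to a constant, its winding number is
$\pm1$. This gives~\eqref{full}.
\end{proof}

\section{Proof of Theorem~\ref{thuni}}

We first identify the dilatation of $h$. If equality holds in~\eqref{qc} at $\rho$,
let $T_j=T=n\log\rho$. Under the other hypothesis, let $T_j\nearrow T=n\log R$. In
both cases $\norm h_{T_j}\le G(T)$. Take $\delta_j\to0$, and let $f_j$ be the
mapping in~\eqref{chain} for the pair $\delta_j,T_j$. Then
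Proposition~\ref{means}(b) applies to $f_j$. Since $f_j$ solves~\eqref{belt} with
the coefficient $\nu(\zeta+\delta_j)$, the limit $\alpha G(t)e^{i\theta}$ has
dilatation $\nu$. After replacing $h$ by $\bar\alpha h$, we therefore have
\begin{equation}\label{nu}
\nu=-\lambda e^{-2\bar\zeta}.
\end{equation}
Moreover,
\begin{equation}\label{limsup}
\limsup_{t\nearrow T}\ \max_{\Gamma_t}\abs h\le G(T).
\end{equation}
In the second case this follows from the hypothesis. In the first case,
\eqref{top} and the domination of $f_j$ by $h$ give $\abs h\ge G(T)$ on $\Gamma_T$.
Since $\norm h_T=G(T)$, it follows that $\abs h\equiv G(T)$ there.

\underline{Case 1}: $\lambda=0$. Now $h$ is holomorphic, and the harmonic function
$g=\log\abs h-t$ has the same mean on all circles $\Gamma_t$. We have $g>-t$, and
$\limsup_{t\nearrow T}\max_{\Gamma_t}g\le0$ by~\eqref{limsup}. So the mean is $0$,
and the convex function $\dashint_{\Gamma_t}\abs g$ tends to $0$ at both ends of
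$(0,T)$. Hence $g\equiv0$, and $h$ is a unimodular multiple of $e^\zeta$.

\underline{Case 2}: $\lambda>0$. For each constant $p=a+ib$, the mapping
\[
H_p=\frac{pe^\zeta+\lambda\bar pe^{-\bar\zeta}}{1+\lambda}
=\left(aG(t)+ibG'(t)\right)e^{i\theta}
\]
solves~\eqref{belt} with the coefficient~\eqref{nu}. Since $G'>0$ for $t>0$, the
equation $h(\zeta)=H_{P(\zeta)}(\zeta)$ defines a continuous function
$P\colon S_T\to\C$. Put $\gamma=G'(T)/G(T)$ and
\[
E=\{a+ib\colon a^2+\gamma^2b^2<1\},\qquad
E_0=\{a+ib\colon a^2+\kappa^2b^2<1\}.
\]
As $\kappa<1$, we have $\gamma>\kappa$. Therefore $E\subset E_0$ and
$\overline E\setminus E_0=\{1,-1\}$. Because $\abs h>1$, the finite cluster values
of $P$ as $t\to0$ lie outside $E_0$. By~\eqref{limsup}, $P$ is bounded as $t\to T$
and its cluster values there lie in $\overline E$.

We claim that $P$ omits $E_0$. This is clear if $P$ is constant, so suppose it is
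not. Then each zero of $h-H_p$ has positive index, and persists when $p$ is changed
slightly. Thus $P$ is an open mapping. For $p\in E_0\setminus\overline E$ we have
$\abs{H_p}<\abs h$ near $\Gamma_0$ and $\abs{H_p}>\abs h$ near $\Gamma_T$. By
Lemma~\ref{rouche}, $P$ omits $E_0\setminus\overline E$. Being open, it omits the
closure of this set, which contains $\partial E$. By connectedness, either $P$ omits
$E_0$ or $P(S_T)\subset E$.

To exclude the second possibility, write
$\dashint_{\Gamma_t}he^{-i\theta}=A_+e^t+A_-e^{-t}$. Comparing the coefficients of
$e^{-\bar\zeta}$ in~\eqref{belt} gives $A_-=\lambda\overline{A_+}$. This means that
$\dashint_{\Gamma_t}P=(1+\lambda)A_+$ for all $t$. If $P(S_T)\subset E$, this
constant belongs to the convex set $E$. On the other hand, the cluster set of $P$ as
$t\to0$ is then a connected subset of $\overline E\setminus E_0$. So the constant is
$\pm1\notin E$, a contradiction. The claim is proved.

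By the claim, the cluster set of $P$ as $t\to T$ is a connected subset of
$\{1,-1\}$. Hence, for one choice of sign, $F=h\mp G(t)e^{i\theta}$ tends to $0$
uniformly as $t\to T$. By reflection, $F$ extends harmonically across $\Gamma_T$.
On that circle $F_\theta=0$, so $F_\zeta=F_{\bar\zeta}=\nu\overline{F_\zeta}$ with
$\abs\nu<1$. The holomorphic function $F_\zeta$ thus vanishes on $\Gamma_T$, hence
identically, and $F\equiv0$.

In both cases $h$ is a unimodular multiple of $h^\lambda(z^n)$ on $S_T$. By real
analyticity, the same is true in all of $\A$. \qed

\section{Proof of Theorem~\ref{thcomp}}

We shall use the following part of \cite[Theorem~1.4]{IKO4}.
\begin{itemize}
\item[$(*)$] If $\Mod\Omega_\circ<\Mod\Omega^*$, then a harmonic homeomorphism of
$\Omega_\circ$ onto $\Omega^*$ exists if and only if $\C\setminus\Omega^*$ is
unbounded.
\end{itemize}
Put $T=\Mod\Omega_\circ$ and $L=\Mod\Omega^*$. If $T<L$ we apply $(*)$, and if $T=L$
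there is a conformal mapping. So assume that $L<T$. Take $n=1$ and identify
$\Omega_\circ$ with $S_T$. Let $\psi$ be a conformal mapping of $S_L$ onto
$\Omega^*$ under which $\Gamma_0$ corresponds to the bounded component $Q$ of
$\C\setminus\Omega^*$.

Since $T<\Mod\Omega$, the given homeomorphism restricts to an injective harmonic
mapping $h$ of a neighborhood of $\overline{S_T}$ into $\Omega^*$. Composing with
$\zeta\mapsto\bar\zeta$ and $\zeta\mapsto T-\zeta$ if necessary, we may assume that
$h$ has positive Jacobian and winds once positively around $Q$. Then
$h=\psi(u_0+iv_0)$, where $0<u_0<L$ and $v_0-\theta$ is single-valued. Let $\nu$ be
the dilatation of $h$, and let $k=\max_{\overline{S_T}}\abs\nu<1$.

We use Lemma~\ref{linear} with $b\equiv1$. For every solution $(s,w)$, the
quasiregular mapping $e^w$ has winding number $1$ and takes the boundary circles to
$C_1$ and $C_{e^s}$. By the argument principle and openness, $w$ is a quasiconformal
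homeomorphism of $S_T$ onto $S_s$. In particular $u>0$ in $S_T$, and the set
$\{u=L\}$ has measure zero. Define
\[
\Theta(w)=\overline{\psi'(w)}\big/\psi'(w)\quad\text{if }0<\re w<L,
\qquad \Theta(w)=0\quad\text{otherwise}.
\]
If solutions $w_j$, modified by imaginary constants, converge uniformly to such a
solution $w$, then $\Theta(w_j)\to\Theta(w)$ almost everywhere, and hence in $L^2$.

Given $(\mu,x,\varepsilon)\in\M\times[0,T]\times[0,1]$, take the solution $(s,w)$
for $\mu$, normalized by $v(x)=v_0(x)$. By Lemma~\ref{linear} and the preceding
observation, the map
\[
(\mu,x,\varepsilon)\longmapsto\left(\varepsilon\nu\,\Theta(w),\
[\,x-u(x)+u_0(x)\,]_0^T,\ [\,\varepsilon+s-L\,]_0^1\right)
\]
takes $\M\times[0,T]\times[0,1]$ continuously into a compact subset of itself. Let
$(\mu,x,\varepsilon)$ be a fixed point. Then $F=\psi\circ w$ satisfies
$F_{\bar\zeta}=\varepsilon\nu\overline{F_\zeta}$ in the open set $\{u<L\}$, so it is
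harmonic there. If $s=L$, then $F$ is the required homeomorphism of $S_T$ onto
$\Omega^*$. We rule out the other two possibilities.

If $s<L$, the third coordinate forces $\varepsilon=0$. Then $\mu=0$, so $w-\zeta$ is
constant and $s=T>L$, a contradiction.

If $s>L$, then $\varepsilon=1$, and $F-h$ solves~\eqref{belt} in $\{u<L\}$. The
function $u-u_0$ is negative at $\zeta=0$ and positive at $\zeta=T$. As in
Proposition~\ref{round}, it follows that $u(x)=u_0(x)$ and $F(x)=h(x)$. Choose
$0<t_1<t_2<L$ such that $t_1<u_0<t_2$ in $\overline{S_T}$. The point $x$ lies
between the Jordan curves $\gamma_j=w^{-1}(\Gamma_{t_j})$, $j=1,2$. We compute the
winding number of $F-h$ on each of them.

The set $h(\overline{S_T})$ lies inside the Jordan curve
$F(\gamma_2)=\psi(\Gamma_{t_2})$. We can contract $h|_{\gamma_2}$ to a point inside
that curve, so $F-h$ has winding number $1$ on $\gamma_2$. The closed region bounded
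by $F(\gamma_1)=\psi(\Gamma_{t_1})$ contains $Q$ and is disjoint from
$h(\overline{S_T})$. We can contract $F|_{\gamma_1}$ within this region to a point of
$Q$, so $F-h$ has winding number $1$ on $\gamma_1$ as well. By the argument
principle, $F-h$ has no zeros between the two curves. This contradicts $F(x)=h(x)$.
\qed

\begin{remark}\label{remcomp}
Suppose that $\Mod\Omega<\infty$ and that $\Omega$ admits a harmonic homeomorphism
onto $\Omega^*$. Then $\C\setminus\Omega^*$ is unbounded. Otherwise
$\Mod\Omega^*=\infty$, and $(*)$ would be violated. By Theorem~\ref{thcomp}, or by a
conformal change of variable when the moduli are equal, every doubly connected
$\Omega_\circ$ with $\Mod\Omega_\circ\le\Mod\Omega$ admits a harmonic homeomorphism
onto $\Omega^*$. This answers \cite[Problem~1.5]{IKO4} affirmatively.

The companion Target Comparison Principle \cite[Problem~1.6]{IKO4} asks, for
nondegenerate targets, whether one may take $\Omega_\circ=\Omega$ in
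Theorem~\ref{thcomp}. We obtain every smaller modulus but do not settle this
endpoint case.
\end{remark}

\end{document}
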